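\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\title{Secret Sharing for Monotone Circuits\\ Needs Superpolynomial Shares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all large $n$ we give an explicit access structure on $n$ participants,
computed by a monotone circuit of size $n^{2+o(1)}$ and depth at most
$\sqrt{\log n}$, such that every perfect scheme for it has a share of entropy
at least
\[
  n^{(1/4-o(1))\log\log n}\,H(S),
\]
where $S$ is the secret. The bound applies to nonlinear schemes and to secrets
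of any length. If one-way functions exist, every polynomial-size monotone
circuit has a computationally secure scheme with polynomial shares, so
information-theoretic security has a superpolynomial price. The best published
lower bound for unrestricted schemes was linear in $n$, which is the most that
Shannon inequalities can prove.

The same construction gives a lower bound of $n^{(1/2-o(1))\log\log k}$ when
all minimal authorised coalitions have size at most a constant $k$. It also
gives a superpolynomial bound for the clique structure, and coNP-hardness of
approximating the share size within any polynomial factor. The proof iterates
one composition theorem, based on conditionally independent copies. The
conjectured exponential lower bound remains open.
\end{abstract}

\section{Introduction}

In a perfect secret-sharing scheme the shares of an authorised coalition
determine the secret, and those of any other coalition are independent of it.
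All known constructions for general access structures have exponentially long
shares, and Beimel conjectures that this is necessary \cite{Beimel}. Structures
computed by small monotone \emph{formulas} have small shares \cite{BL}. For
monotone \emph{circuits}, Yao's scheme has polynomial shares, but it is only
computationally secure (see \cite{Vinod,ABIKLV}). We show that no perfect
scheme can match it.

Csirmaz proved that some share may need to be $\Omega(n/\log n)$ times as large
as the secret, and that Shannon inequalities cannot prove more than $O(n)$
\cite{Csirmaz}. Williamson recently attained this ceiling \cite{Williamson}.
Non-Shannon inequalities in boundedly many variables are subject to polynomial
ceilings as well \cite{BO,MPY}. The copy lemma and related tools have improved
the constants for small structures \cite{FKMP,GR}. For \emph{linear} schemes,
superpolynomial and exponential bounds are known \cite{BGW,PR}, even for
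functions with small monotone circuits \cite{RPRC}. Those proofs rest on matrix
rank and say nothing about general schemes. We know of no published superlinear
bound without such a restriction.

Our structure comes from a product of an outer structure $F$ and an inner
structure $G$. Each participant of $F$ is replaced by a small selector, which
points to one of $M$ copies of $G$. Suppose that $F$ and $G$ both require
shares of relative size $\Lambda$. Take a scheme for the product, fix one copy
of $G$, and resample the secret and the other relevant shares $N$ times, given
the shares of that copy. If the resampled secrets stay hidden from the
unauthorised coalitions of $G$, then $G$ is carrying a secret $N$ times too
long. If they do not, the samples can stand in for the copy of $G$. They carry
only about an $N/M$ fraction of a share's worth of information about it, so we
obtain a smaller scheme for $F$. With $N\approx\sqrt M$, the product therefore
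requires shares of size about $\Lambda\sqrt M$. The $M$ copies of $G$ can have
almost all their participants in common, so the number of participants stays
close to $M$ and the step can be repeated.

Several ingredients are borrowed. The selector and its chain-rule analysis are
a form of Csirmaz's construction \cite{Csirmaz}. Conditioning on a random
prefix to reduce correlation is also used in \cite{RT}. Conditionally
independent copies go back to Zhang and Yeung \cite{ZY98}, and we analyse them
by the leave-one-out symmetry familiar from learning theory \cite{HLW}.
Amplifying entropy bounds through a product was done for index coding in
\cite{BKL}.

\section{Test systems and entropy inequalities}

Random variables take finitely many values, and logarithms have base $2$. For a
family $x=(x_p)_{p\in P}$ and $E\subseteq P$, write $x_E=(x_p)_{p\in E}$. An
access structure $\Gamma$ on $P$ is an upward-closed family of coalitions,
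called authorised. A secret $S$ with $H(S)>0$ and shares $x$ form a
\emph{perfect scheme} for $\Gamma$ if
\[
 H(S\mid x_E)=0\quad(E\in\Gamma),\qquad
 H(S\mid x_E)=H(S)\quad(E\notin\Gamma).
\]

We often draw coalitions at random, independently of the shares. The draw is
then part of the conditioning: for a random $E$, the quantity $H(T\mid x_E)$ is
the average over the values of $E$. We say that $V$ is \emph{generated from}
$U$ if it is a function of $U$ and of fresh independent randomness.

A \emph{test system} consists of the following data.
\begin{itemize}
\item An access structure $\Gamma$ on a set $P$, and a partition of $P$ into
 $a$ \emph{colours}. Every minimal authorised coalition has exactly one member
 of each colour.
\item A subset $Q\subseteq P$, called the \emph{core}.
\item A random minimal authorised coalition $A$.
\item A random \emph{cut} $C\subseteq P$, always satisfying
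 $P\setminus C\notin\Gamma$ and $|C|\le c$.
\end{itemize}
The system is \emph{$K$-spread} if $\Pr[p\in A]\le 1/K$ for every $p\notin Q$.
It is \emph{$(\eps,\eta)$-sound}, where $\eps,\eta\ge0$, if all jointly
distributed variables $(x_p)_{p\in P}$ and $T$ satisfy
\begin{equation}\label{eq:sound}
 H(T\mid x_{P\setminus C})-H(T\mid x_A)
 \le \eps\max_{p\in P}H(x_p)+\eta H(T).
\end{equation}
The variables in \eqref{eq:sound} need not form a scheme. If they do form a
perfect scheme with secret $T$, the left side equals $H(T)$. Some share then has
entropy at least $(1-\eta)H(T)/\eps$.

The \emph{entropy vector} of $(X_i)_{i\in I}$ is the function
$J\mapsto H(X_J)$. Limits of entropy vectors are called \emph{almost entropic}.
We use two published facts.
\begin{enumerate}
\item The almost entropic vectors on $I$ form a convex cone \cite{ZY97}.
\item If $h$ is almost entropic, then so is its tight part \cite{MC}
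\[
 h^{\mathrm{ti}}(J)=h(J)-\sum_{i\in J}\bigl(h(I)-h(I\setminus\{i\})\bigr).
\]
\end{enumerate}

\begin{lemma}\label{lem:tight}
In an $(\eps,\eta)$-sound system, all jointly distributed $x$, $T$ and $W$
satisfy
\[
 H(T\mid x_{P\setminus C},W)-H(T\mid x_A,W)
 \le \eps\max_{p\in P}I\bigl(x_p;T,x_{P\setminus\{p\}}\mid W\bigr)+\eta H(T).
\]
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:sound} are continuous functions of the entropy vector
of $(x,T)$, so the inequality holds for all almost entropic vectors. Let $h$
list the joint entropies of $(x,T)$ conditioned on $W$. It is a convex
combination of entropy vectors, so $h$ and $h^{\mathrm{ti}}$ are almost
entropic. Apply \eqref{eq:sound} to $h^{\mathrm{ti}}$. Tightening subtracts the
same number $H(T\mid x_P,W)$ from both terms on the left. On the right,
$h^{\mathrm{ti}}(p)=I(x_p;T,x_{P\setminus\{p\}}\mid W)$ and
$h^{\mathrm{ti}}(T)\le H(T)$.
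\end{proof}

\section{A shared-pool access structure}\label{s:structure}

Fix integers $q\ge2$ and $L\ge1$. Let $F$ and $G$ be test systems, whose data
we distinguish by subscripts, and let $P_1,\dots,P_{a_F}$ be the colours of
$F$. Choose an integer $M$ with
\[
 2|P_F|\le M\le q^L,
\]
and let $\cZ$ consist of the first $M$ strings of $[q]^L$ in lexicographic
order. We call these strings \emph{versions}. We now define the product $F*G$.

\paragraph{Participants.}
There are three kinds:
\begin{itemize}
\item \emph{selectors} $(p,i,d)$, for $p\in P_F$, $i\in[L]$ and $d\in[q]$;
\item \emph{private} participants $(j,z,u)$, for $j\in[a_F]$, $z\in\cZ$ and
 $u\in Q_G$;
\item \emph{pooled} participants $(j,u)$, for $j\in[a_F]$ and
 $u\in P_G\setminus Q_G$.
\end{itemize}
Define $\iota_{j,z}(u)=(j,z,u)$ for $u\in Q_G$, and $\iota_{j,z}(u)=(j,u)$ for
$u\in P_G\setminus Q_G$. Thus each colour $j$ of $F$ receives $M$ copies
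$\iota_{j,z}(P_G)$ of $G$, which coincide outside their cores. For $p\in P_F$
and $z=(z^{(1)},\dots,z^{(L)})\in\cZ$, put
\[
 X(p,z)=\{(p,i,z^{(i)}):i\in[L]\}.
\]

\paragraph{Authorised coalitions.}
A participant $p\in P_j$ is \emph{active} in a coalition $E$ if
\begin{equation}\label{eq:active}
 X(p,z)\subseteq E\quad\text{and}\quad\iota_{j,z}^{-1}(E)\in\Gamma_G
 \qquad\text{for some }z\in\cZ.
\end{equation}
The coalition $E$ is authorised if its active participants form a member of
$\Gamma_F$.

\paragraph{Colours and core.}
Each colour $j$ of $F$ gives $L+a_G$ new colours. For each $i\in[L]$, one of
them consists of the selectors $(p,i,d)$ with $p\in P_j$. For each colour of
$G$, one consists of the images of its members under all the maps
$\iota_{j,z}$. The new core consists of the selectors $(p,i,d)$ with
$p\in Q_F$.

\paragraph{The random coalition.}
Draw $A_F=\{p_1,\dots,p_{a_F}\}$, where $p_j\in P_j$. Independently for each
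$j$, draw a uniform version $z_j$ and a sample $A_j$ of $A_G$. Put
\begin{equation}\label{eq:A}
 E_j=X(p_j,z_j)\cup\iota_{j,z_j}(A_j),\qquad A=E_1\cup\dots\cup E_{a_F}.
\end{equation}

\paragraph{The random cut.}
Draw $C_F$. Independently for each $j$, draw a uniformly random injection
$\zeta\colon P_j\to\cZ$, and independent samples $C_{j,z}$ of $C_G$ for all
$z\in\cZ$. For each $j$ and each $p\in C_F\cap P_j$, the cut $C$ contains
\begin{equation}\label{eq:C}
 \text{the selectors of $p$ outside }X(p,\zeta(p)),
 \quad\text{and the set}\quad\iota_{j,\zeta(p)}(C_{j,\zeta(p)}).
\end{equation}
It contains nothing else.

\begin{lemma}\label{lem:product}
The product $F*G$ is a test system, with
\[
 a=a_F(L+a_G),\qquad c=c_F(qL+c_G),\qquad |Q|=qL|Q_F|,
\]
\[
 |P|\le qL|P_F|+a_F\bigl(M|Q_G|+|P_G|\bigr).
\]
If $F$ and $G$ are $K$-spread and $M\ge K$, then $F*G$ is $K$-spread.
\end{lemma}

\begin{proof}
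Consider all sets of the form \eqref{eq:A} in which $A_F$ and the $A_j$ are
minimal authorised coalitions. They are authorised, they have one member of
each colour, and every authorised coalition contains one of them. Hence they
are exactly the minimal authorised coalitions.

Let $p\in C_F\cap P_j$. In $P\setminus C$, only the version $\zeta(p)$ satisfies
the first condition of \eqref{eq:active}, and it fails the second. So no member
of $C_F$ is active, and $P\setminus C$ is unauthorised.

The counts follow from the definitions. A selector of $p\notin Q_F$ lies in $A$
with probability at most $\Pr[p\in A_F]$. For a private participant the
probability is at most $1/M$, and for a pooled participant $(j,u)$ it is
$\Pr[u\in A_G]$.
\end{proof}

We iterate the product $R\ge1$ times. Set
\begin{equation}\label{eq:param}
 g=(2qL)^{2^R},\qquad D=(4g)^{R+1},\qquad \Delta=(4g)^{R+3},\qquad
 \rho_r=\Delta^{2^r-1},\qquad \rho=\Delta^{2^R}.
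\end{equation}
For every positive integer $K$, let $\cD_0(K)$ have a single participant $p$,
with $\Gamma=\{\{p\}\}$ and $Q=A=C=\{p\}$. For $0\le r<R$ and
$\rho_{r+1}K\le q^L$, define
\begin{equation}\label{eq:rec}
 \cD_{r+1}(K)=\cD_r(K)*\cD_r(gDM),\qquad\text{using }M=2\rho_rK\text{ versions}.
\end{equation}
The following is our main result. Section~\ref{s:track} proves it, and checks
that \eqref{eq:rec} is well defined, using the inequalities of
Sections~\ref{s:sample} and~\ref{s:cert}.

\begin{theorem}\label{thm:main}
Let $N\ge\rho$ be an integer with $\rho N^2\le q^L$. The system $\cD_R(N^2)$
has at most $\rho N^2$ participants and at most $(2L)^{2^R}$ colours. It is
$(\eps,\eta)$-sound with
\[
 \eps=\Bigl(\frac{5g^2}{N}\Bigr)^{R},\qquad \eta=\frac1{4g}.
\]
Its access structure is computed by a monotone circuit of unbounded fan-in,
with depth less than $2^{R+1}$ and at most $\rho(\rho N^2)^2$ wires.
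\end{theorem}

\section{The sampling inequality}\label{s:sample}

The next lemma says that an unauthorised coalition, helped by enough samples,
predicts a variable almost as well as an authorised coalition does.

\begin{lemma}\label{lem:sample}
Fix an $(\eps,\eta)$-sound system and an integer $N\ge1$. Let
$(x_p)_{p\in P}$, $W$, $Y$ and $T$ be jointly distributed, with
$H(x_p)\le\sigma$ for all $p$, and put $U=(x_P,W)$. Generate from $U$ a list
\[
 V=\bigl((Y_1,T_1),\dots,(Y_{N-1},T_{N-1})\bigr)
\]
of independent samples from the conditional law of $(Y,T)$ given $U$. Then
\begin{equation}\label{eq:serve}
 H(T\mid Y,V,x_{P\setminus C},W)
 \le H(T\mid Y,x_A,W)+\frac{\eps\sigma}{N}+\eta H(T).
\end{equation}
Moreover, every function $U'$ of $U$ satisfies
\begin{equation}\label{eq:small}
 I(V;U\mid U')\le N\cdot I(Y,T;U\mid U').
\end{equation}
\end{lemma}

\begin{proof}
Put $(Y_N,T_N)=(Y,T)$, $\mathbf Y=(Y_1,\dots,Y_N)$ and
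$\mathbf T=(T_1,\dots,T_N)$. Given $U$, the $N$ pairs are independent and
identically distributed. Apply Lemma~\ref{lem:tight} to $\mathbf T$,
conditioning on $(\mathbf Y,W)$:
\[
 H(\mathbf T\mid\mathbf Y,x_{P\setminus C},W)
 \le H(\mathbf T\mid\mathbf Y,x_A,W)+\eps\sigma+\eta NH(T).
\]
By subadditivity,
\[
 H(\mathbf T\mid\mathbf Y,x_A,W)
 \le\sum_{i=1}^N H(T_i\mid Y_i,x_A,W)=N\cdot H(T\mid Y,x_A,W).
\]
By the chain rule and the symmetry of the pairs,
\begin{align*}
 H(\mathbf T\mid\mathbf Y,x_{P\setminus C},W)
 &\ge\sum_{i=1}^N H\bigl(T_i\mid(T_k)_{k\ne i},\mathbf Y,x_{P\setminus C},W\bigr)\\
 &=N\cdot H(T\mid Y,V,x_{P\setminus C},W).
\end{align*}
Dividing by $N$ gives \eqref{eq:serve}. For \eqref{eq:small}, subtract the
identity $H(V\mid U)=(N-1)H(Y,T\mid U)$ from the inequality
$H(V\mid U')\le(N-1)H(Y,T\mid U')$.
\end{proof}

\section{The certificate for a product}\label{s:cert}

\begin{proposition}\label{prop:product}
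Suppose that $F$ is $(\eps_F,\eta_F)$-sound, and that $G$ is
$(\eps_G,\eta_G)$-sound and $K_G$-spread. Put $b=a_F(c_G+L+a_G)+qL$. For every
integer $N\ge1$, the product $F*G$ is $(\eps,\eta)$-sound with
\[
 \eps=\frac{a_F\eps_G}{N}+\frac{2bN\eps_F}{M},\qquad
 \eta=\eta_F+a_F\Bigl(\eta_G+\frac{Mc_G}{K_G}\Bigr)+\frac{2N\eps_F}{M}.
\]
\end{proposition}

\begin{proof}
Fix variables $(x_e)_{e\in P}$ and $T$, where $P$ is the participant set of
$F*G$, and let $\sigma=\max_eH(x_e)$. In this proof we write $a$ for $a_F$. We
construct a variable $V_p$ for each $p\in P_F$, and then apply the soundness of
$F$ to these variables.

\paragraph{The public coalitions.}
For each colour $j$, take the injection $\zeta$ on $P_j$ and the cuts $C_{j,z}$
used in \eqref{eq:C}. Draw a size uniformly from $\{0,\dots,M-|P_j|\}$, and let
$J_j$ be a uniformly random subset of $\cZ\setminus\zeta(P_j)$ of that size.
Write
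\[
 \Theta_j=\bigl(\zeta|_{P_j},(C_{j,z})_{z\in\cZ},J_j\bigr).
\]
The $\Theta_j$ are independent of one another, of $(x,T)$, of $C_F$, and of the
draws in \eqref{eq:A}. For $J\subseteq\cZ$, let
\[
 O_j(J)=\bigcup_{z\in\cZ}\iota_{j,z}(P_G)\ \setminus\
        \bigcup_{z\in\cZ\setminus J}\iota_{j,z}(C_{j,z}).
\]
This coalition increases with $J$. Put $X_j=\bigcup_{p\in P_j}X(p,\zeta(p))$,
and for $p\in P_j$ define
\[
 \Omega_j=X_j\cup O_j(J_j),\qquad
 U_p=X_j\cup O_j\bigl(J_j\cup\{\zeta(p)\}\bigr).
\]
We use two properties of these coalitions.
\begin{itemize}
\item[(i)] The coalition $U_p$ does not depend on $C_{j,\zeta(p)}$, and
 $\Omega_j=U_p\setminus\iota_{j,\zeta(p)}(C_{j,\zeta(p)})$. In particular,
 $|U_p\setminus\Omega_j|\le c_G$.
\item[(ii)] The cut $C$ is disjoint from every $\Omega_j$, and from every $U_p$
 with $p\notin C_F$. Indeed, these coalitions contain no selectors outside the
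 sets $X_j$. Also, if $p'\in C_F\cap P_j$ and $p\in P_j\setminus C_F$, then
 $\zeta(p')\notin J_j\cup\{\zeta(p)\}$.
\end{itemize}
Let $W_0$ be constant, and let $W_j=(W_{j-1},\Theta_j,x_{\Omega_j})$.

We construct the $V_p$ one colour at a time. For $p\in P_j$, the variable $V_p$
will be generated from $(W_j,x_{U_p})$, using randomness of its own. With the
notation of \eqref{eq:A}, define
\[
 h_j=H\bigl(T\mid W_j,V_{p_1},\dots,V_{p_j},x_{E_{j+1}},\dots,x_{E_a}\bigr),
 \qquad 0\le j\le a.
\]
Thus $h_0=H(T\mid x_A)$ and $h_a=H(T\mid W_a,V_{A_F})$.

\paragraph{Replacing one colour.}
Suppose that the colours before $j$ have been treated, and fix $p\in P_j$. If
$\Pr[p_j=p]=0$, let $V_p$ be constant. Otherwise let $\tau$ be a fresh sample of
$\bigl(A_F,(z_k,A_k)_{k>j}\bigr)$ conditioned on $p_j=p$. Put
\[
 Y=\bigl(\tau,V_{p_1},\dots,V_{p_{j-1}},x_{E_{j+1}},\dots,x_{E_a}\bigr),
\]
where the $p_k$ and $E_k$ are those specified by $\tau$. The tuple
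$(x,T,W_{j-1},Y)$ is independent of $\Theta_j$.

Fix all of $\Theta_j$ except the cut $C_{j,z}$, where $z=\zeta(p)$. By (i), this
determines $U_p$. For $u\in P_G$, put
\[
 x'_u=\begin{cases}
  x_{\iota_{j,z}(u)}&\text{if }\iota_{j,z}(u)\in U_p,\\
  \text{a constant}&\text{otherwise,}
 \end{cases}
 \qquad\text{and}\qquad
 W=\bigl(W_{j-1},x_{U_p\setminus\iota_{j,z}(P_G)}\bigr).
\]
Apply Lemma~\ref{lem:sample} to the system $G$ and the variables $x',W,Y,T$,
and let $V_p$ be the resulting list of samples. It is generated from
$(x'_{P_G},W)$, which is equivalent to $(W_{j-1},x_{U_p})$. The generating map
depends on the fixed part of $\Theta_j$ and on the joint \emph{law} of the
variables. It does not use the value of $\tau$, of $C_{j,z}$, or of any other
$V_{p'}$.

We may therefore take $C_{j,z}$ as the random cut in \eqref{eq:serve}. By (i),
the conditioning on its left side is then equivalent to
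$(Y,V_p,W_{j-1},x_{\Omega_j})$.

On its right side, $W$ contains $W_{j-1}$ and $x_{X(p,z)}$. Also $x'_{A_G}$
equals $x_{\iota_{j,z}(A_G)}$ unless $\iota_{j,z}(A_G)\not\subseteq U_p$. The
members of $\iota_{j,z}(P_G)\setminus U_p$ come from the cuts of other
versions, so they are pooled participants, and there are at most $Mc_G$ of
them. The exceptional event thus has probability at most $Mc_G/K_G$. On that
event we bound the conditional entropy by $H(T)$.

Now average over the fixed part of $\Theta_j$. Since $\zeta(p)$ is uniform on
$\cZ$, we obtain
\[
 H(T\mid W_j,Y,V_p)
 \le H\bigl(T\mid W_{j-1},Y,x_{X(p,z_j)\cup\iota_{j,z_j}(A_j)}\bigr)+\delta,
\]
where
\[
 \delta=\frac{\eps_G\sigma}{N}+\Bigl(\eta_G+\frac{Mc_G}{K_G}\Bigr)H(T).
\]
Averaging over $p$ with weights $\Pr[p_j=p]$ gives $h_j\le h_{j-1}+\delta$.
Consequently,
\begin{equation}\label{eq:hybrid}
 H(T\mid W_a,V_{A_F})\le H(T\mid x_A)+a\delta.
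\end{equation}

\paragraph{The size of a replacement.}
Keep $p\in P_j$, $\tau$ and $Y$ as above. For each value of $\Theta_j$, apply
\eqref{eq:small} with $U'=(W_{j-1},x_{\Omega_j})$. Averaging gives
\begin{equation}\label{eq:size1}
 I(V_p;x_{U_p}\mid W_j)\le N\cdot I(Y,T;x_{U_p}\mid W_j).
\end{equation}
Let $Z$ consist of
\begin{itemize}
\item the variable $T$;
\item the variables $x_{U_{p_k}\setminus\Omega_k}$ for $k<j$;
\item the variables $x_{E_k}$ for $k>j$;
\item the variables of all $qL$ selectors of $p$.
\end{itemize}
Given $\tau$ and $\Theta_1,\dots,\Theta_{j-1}$, this is $T$ together with at
most $b$ of the $x_e$. Hence
\begin{equation}\label{eq:Z}
 H(Z\mid\tau,W_{j-1})\le H(T)+b\sigma.
\end{equation}
Each $V_{p_k}$ with $k<j$ is generated from variables determined by
$(\tau,W_{j-1},Z)$, and $\tau$ is independent of $(x,W_j)$. Data processing
therefore gives
\[
 I(Y,T;x_{U_p}\mid W_j)\le I(Z;x_{U_p}\mid W_j,\tau).
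\]
Put $W'=\bigl(\tau,W_{j-1},x_{X_j\setminus X(p,\zeta(p))}\bigr)$. For fixed
$\Theta_j$, the variable $x_{X(p,\zeta(p))}$ is a function of $Z$. Moving it out
of the conditioning cannot decrease the mutual information, so
\begin{equation}\label{eq:size2}
 I(Y,T;x_{U_p}\mid W_j)\le
 I\bigl(Z;x_{O_j(J_j\cup\{\zeta(p)\})}\mid W',x_{O_j(J_j)},\Theta_j\bigr).
\end{equation}

Now fix all the cuts $C_{j,z}$, and the versions $\zeta(p')$ for
$p'\in P_j\setminus\{p\}$. There remain $m=M-|P_j|+1>M/2$ versions. List them in
a uniformly random order $v_1,\dots,v_m$, and choose $t$ uniformly from
$\{0,\dots,m-1\}$. The pair $(\{v_1,\dots,v_t\},v_{t+1})$ has exactly the
conditional law of $(J_j,\zeta(p))$. Neither $Z$ nor $W'$ depends on this pair.
For each order, the coalitions $O^t=O_j(\{v_1,\dots,v_t\})$ increase with $t$,
so the chain rule gives
\[
 \sum_{t=0}^{m-1}I\bigl(Z;x_{O^{t+1}}\mid W',x_{O^t}\bigr)\le H(Z\mid W').
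\]
By \eqref{eq:Z}, the right side of \eqref{eq:size2} is thus at most
$(H(T)+b\sigma)/m$. With \eqref{eq:size1}, this yields
\begin{equation}\label{eq:size}
 I(V_p;x_{U_p}\mid W_j)\le s,\qquad\text{where }
 s=\frac{2N}{M}\bigl(H(T)+b\sigma\bigr).
\end{equation}

\paragraph{The outer system.}
Let $\Theta=(\Theta_1,\dots,\Theta_a)$ and $p\in P_j$. Given $(W_j,x_{U_p})$,
the variable $V_p$ is independent of $(x,T,\Theta,V_{P_F\setminus\{p\}})$. Since
$W_a$ contains $W_j$ and is a function of $(x,\Theta)$,
\begin{align*}
 I\bigl(V_p;T,V_{P_F\setminus\{p\}}\mid W_a\bigr)
 &\le I\bigl(V_p;x,T,\Theta,V_{P_F\setminus\{p\}}\mid W_j\bigr)\\
 &=I(V_p;x_{U_p}\mid W_j)\le s.
\end{align*}
Apply Lemma~\ref{lem:tight} to the system $F$ and the variables $V_p$,
conditioning on $W_a$:
\begin{equation}\label{eq:outer}
 H(T\mid W_a,V_{P_F\setminus C_F})
 \le H(T\mid W_a,V_{A_F})+\eps_Fs+\eta_FH(T).
\end{equation}
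Finally, fix $\Theta$ and $C_F$, which determine $C$. By (ii), the variables
$W_a$ and $V_p$, for $p\notin C_F$, are generated from $x_{P\setminus C}$. Data
processing and averaging give
\begin{equation}\label{eq:private}
 H(T\mid x_{P\setminus C})\le H(T\mid W_a,V_{P_F\setminus C_F}).
\end{equation}
Adding \eqref{eq:hybrid}, \eqref{eq:outer} and \eqref{eq:private}, we obtain
\[
 H(T\mid x_{P\setminus C})-H(T\mid x_A)\le a\delta+\eps_Fs+\eta_FH(T).
\]
Substituting the values of $\delta$ and $s$ proves the proposition.
\end{proof}

\section{Tracking the parameters of the recursion}\label{s:track}

We now prove Theorem~\ref{thm:main}. Put $n=\rho N^2$, and write $a_r$, $c_r$
and $Q_r$ for the data of $\cD_r(K)$.

\paragraph{Colours, cuts and cores.}
By Lemma~\ref{lem:product}, we have $a_{r+1}\le2La_r^2$,
$c_{r+1}\le2qLc_r^2$ and $|Q_{r+1}|=qL|Q_r|$. All three start at $1$. For
$r\le R$ it follows that
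\[
 a_r\le(2L)^{2^r-1},\qquad a_r,\ c_r,\ |Q_r|\le(2qL)^{2^r-1}\le g.
\]
Since also $qL\le g$, the constant $b$ of Proposition~\ref{prop:product} is at
most $4g^2$ in every product.

\paragraph{Participants and spread.}
We show by induction that, when $\rho_rK\le q^L$, the system $\cD_r(K)$ is well
defined, is $K$-spread, and has at most $\rho_rK$ participants. This is clear
for $r=0$. For the inductive step, note that $\rho_{r+1}=\Delta\rho_r^2$ and
$\Delta\ge5g^2D$. In \eqref{eq:rec}, each of $M$, $\rho_rK$ and $\rho_r\cdot gDM$
is therefore at most $\rho_{r+1}K\le q^L$. So both factors are defined, and
$2|P_F|\le M\le q^L$. By Lemma~\ref{lem:product}, the product is $K$-spread, and
its number of participants is at most
\[
 g\rho_rK+g(gM+\rho_rgDM)\le5g^2D\rho_r^2K\le\rho_{r+1}K.
\]
In particular, every system used in building $\cD_R(N^2)$ has $K\ge N^2$ and at
most $n$ participants, and every product has $2N^2\le M\le n$.

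\paragraph{Soundness.}
We claim that every system of level $r$ in this construction is sound with
\[
 \eps_r=\Bigl(\frac{5g^2}{N}\Bigr)^r,\qquad \eta_r=\frac{(4g)^r}{D}.
\]
For $r=0$ this follows from $H(T)-H(T\mid x_p)\le H(x_p)$. Since
$N\ge\rho\ge5g^2D$, we have $\eps_r\le1$ and $N\ge D$. In \eqref{eq:rec} the
inner system is $gDM$-spread, so $Mc_G/K_G\le1/D$.
Proposition~\ref{prop:product} then gives soundness at level $r+1$, because
\begin{align*}
 \frac{g\eps_r}{N}+\frac{2\cdot4g^2N\eps_r}{2N^2}
   &\le\frac{5g^2}{N}\,\eps_r=\eps_{r+1},\\
 \eta_r+g\Bigl(\eta_r+\frac1D\Bigr)+\frac1N
   &\le2g\eta_r+\frac{2g}{D}\le\eta_{r+1}.
\end{align*}
At level $R$ we have $\eta_R=1/(4g)$, as required.

\paragraph{The circuit.}
Let $s_r$ bound the number of wires at level $r$. Let $t_r$ bound the number of
wires entering gates that depend on a core input. We have $s_0=t_0=0$.

For each colour $j$ of $F$, evaluate the $M$ copies of $G$. The gates that do
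not depend on the core of $G$ are common to all the copies, so this costs at
most $s_r+Mt_r$ wires. Next compute the activity \eqref{eq:active} of each
$p\in P_F$ as an OR of ANDs, using $M(L+2)\le3gn$ wires. Feed the results into
the circuit for $F$.

The gates that depend on the new core are the activity gates of the members of
$Q_F$, and the gates of $F$ that depend on $Q_F$. Hence
$t_{r+1}\le t_r+3g^2n$, and so $t_r\le3Rg^2n$. It follows that
\[
 s_{r+1}\le s_r+3gn^2+g(s_r+nt_r)\le2gs_r+6Rg^3n^2,
\]
and therefore $s_R\le6Rg^3(2g)^Rn^2\le\Delta n^2\le\rho n^2$. The depth
satisfies $d_0=0$ and $d_{r+1}\le2d_r+2$, so $d_R\le2^{R+1}-2$. This completes
the proof of Theorem~\ref{thm:main}.

\section{Consequences for share size and complexity}

The \emph{information ratio} of an access structure is
\[
 \sigma(\Gamma)=\inf\frac{\max_pH(x_p)}{H(S)},
\]
where the infimum ranges over its perfect schemes. Theorem~\ref{thm:main},
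together with $5g^2\le\rho$, gives $\sigma(\Gamma)\ge\frac34(N/\rho)^R$ for the
structure of $\cD_R(N^2)$. Also, by \eqref{eq:param},
\begin{equation}\label{eq:rho}
 \rho\le(2qL)^{\kappa},\qquad\text{where }\kappa=(R+3)2^{2R+1}.
\end{equation}
Below we pad the structure to exactly $n$ participants by adding ones that
belong to no minimal authorised coalition.

\begin{corollary}\label{cor:circuit}
For all large $n$ there is an access structure $\Gamma_n$ on $n$ participants
with
\[
 \sigma(\Gamma_n)\ge n^{(1/4-o(1))\log\log n}.
\]
It is computed by a monotone circuit with $n^{2+o(1)}$ wires and depth at most
$\sqrt{\log n}$. The circuit can be constructed in time polynomial in $n$.
\end{corollary}

\begin{proof}
Take $q=2$, $L=\lceil\log n\rceil$ and
$R=\lfloor\frac12\log\log n-2\log\log\log n\rfloor$. By \eqref{eq:rho},
$\log\rho=O(\log n/(\log\log n)^2)$, so $\rho=n^{o(1)}$. Put
$N=\lfloor\sqrt{n/\rho}\rfloor$. For large $n$ we have $N\ge\rho$,
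$\rho N^2\le n\le q^L$ and $2^{R+1}\le\sqrt{\log n}$. Finally,
$(N/\rho)^R=n^{(1/2-o(1))R}$.
\end{proof}

\begin{corollary}\label{cor:rank}
For each $R\ge2$ there is a constant $k$, with $\log\log k\le R+O(\log R)$,
such that the following holds for all large $n$. Some explicit access structure
$\Gamma$ on $n$ participants has all its minimal authorised coalitions of size
at most $k$, and
\[
 \sigma(\Gamma)\ge n^{R/2-1}.
\]
It is computed by a polynomial-size monotone circuit of depth less than
$2^{R+1}$.
\end{corollary}

\begin{proof}
Take $L=2R\kappa$, $q=\lceil n^{1/L}\rceil$,
$N=\lfloor\sqrt{n/\rho}\rfloor$ and $k=(2L)^{2^R}$. By \eqref{eq:rho},
$\rho=O_R(n^{1/(2R)})$. Hence $N\ge\rho$ for large $n$, and
$(N/\rho)^R=\Omega_R(n^{R/2-3/4})$.
\end{proof}

In the \emph{clique structure} with parameters $(m,k)$, the participants are
the edges of the complete graph on $m$ vertices. A set of edges is authorised
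if it contains a clique on $k$ vertices.

\begin{corollary}
For infinitely many $m$ there is a $k$ for which the clique structure has
information ratio $m^{\Omega(\log\log m)}$.
\end{corollary}

\begin{proof}
We use the standard encoding of a monotone circuit as a clique instance,
applied to $\Gamma_n$. Make one group of vertices for each input and each gate.
Each group has an \emph{off} vertex, except the group of the output. An input
has one \emph{on} vertex. An AND gate has one on vertex, which demands all its
predecessors. An OR gate has one on vertex for each predecessor, which demands
that predecessor. Join two vertices in different groups unless one demands a
node whose off vertex is the other. Add an apex joined to every vertex, and let
$k$ be the number of groups plus one. The number of vertices satisfies
$n\le m\le n^{2+o(1)}$.

Assign to participant $p$ the edge from the apex to the on vertex of input $p$,
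and call the other edges of this graph fixed. The fixed edges and the edges of
a coalition $E$ contain a $k$-clique exactly when the circuit accepts $E$.
Given a scheme for the clique structure, hand each participant the shares of
its own edge and of all fixed edges. This is a perfect scheme for $\Gamma_n$,
and its ratio is larger by a factor of at most $m^2$.
\end{proof}

Applebaum and Nir showed that estimating share size is coNP-hard, with a gap
determined by the available explicit lower bounds \cite{AN}. A reduction of
their kind now gives a superpolynomial gap for circuits.

\begin{corollary}
Given a monotone circuit of size $s$ for $\Gamma$, it is coNP-hard to
distinguish $\sigma(\Gamma)\le1$ from
$\sigma(\Gamma)\ge s^{\Omega(\log\log s)}$.
\end{corollary}

\begin{proof}
Let $\varphi$ be a CNF formula of length $n$. Treat each literal $y_i$ or
$\bar y_i$ as a participant, so that $\varphi$ becomes a monotone formula. With
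$\Gamma_n$ on a separate set of participants, let $\Gamma$ be computed by
\[
 \bigvee_i(y_i\wedge\bar y_i)\ \vee\
 \Bigl(\varphi\wedge\bigwedge_i(y_i\vee\bar y_i)\wedge\Gamma_n\Bigr).
\]
If $\varphi$ is unsatisfiable, the second term implies the first. Then $\Gamma$
is a disjunction of disjoint pairs, and $\sigma(\Gamma)\le1$. Otherwise, take a
scheme for $\Gamma$ and give every participant of $\Gamma_n$ the shares of the
literals of one satisfying assignment, in addition to its own. This shows that
$\sigma(\Gamma_n)\le(n+1)\sigma(\Gamma)$.
\end{proof}

\paragraph{Bit lengths and imperfect schemes.}
Suppose that the secret is a uniform $\ell$-bit string. A share stored in $w$
bits has entropy at most $w$, so every perfect scheme for $\Gamma_n$ has a share
of at least
\[
 \ell\cdot n^{(1/4-o(1))\log\log n}
\]
bits, for every $\ell\ge1$. Perfection is not essential. Suppose only that
$H(S\mid x_E)\le\alpha H(S)$ for authorised $E$ and
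$H(S\mid x_E)\ge\beta H(S)$ for unauthorised $E$, where $\alpha<\beta$ are
constants. The left side of \eqref{eq:sound} is then at least
$(\beta-\alpha)H(S)$. Since $\eta=1/(4g)$ tends to zero, the bounds of
Corollaries~\ref{cor:circuit} and~\ref{cor:rank} still hold.

\paragraph{What remains open.}
These results fall short of the conjectured $2^{\Omega(n)}$ bound, and also of
the $n^{\Omega(\log n)}$ bound that has long been known for linear schemes.
Each round of \eqref{eq:rec} adds about $1/2$ to the exponent, but it at least
squares the number of colours. This recursion therefore cannot run for more
than $O(\log\log n)$ rounds on $n$ participants.

\begin{thebibliography}{99}

\bibitem{ABIKLV}
B.~Applebaum, A.~Beimel, Y.~Ishai, E.~Kushilevitz, T.~Liu and
V.~Vaikuntanathan. Succinct computational secret sharing. In \emph{STOC}, 2023.

\bibitem{AN}
B.~Applebaum and O.~Nir. The meta-complexity of secret sharing. In
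\emph{STOC}, 2025.

\bibitem{BGW}
L.~Babai, A.~G\'al and A.~Wigderson. Superpolynomial lower bounds for monotone
span programs. \emph{Combinatorica} 19(3), 1999.

\bibitem{Beimel}
A.~Beimel. Secret-sharing schemes: a survey. In \emph{IWCC}, 2011.

\bibitem{BO}
A.~Beimel and I.~Orlov. Secret sharing and non-Shannon information
inequalities. \emph{IEEE Trans. Inf. Theory} 57(9), 2011.

\bibitem{BL}
J.~Benaloh and J.~Leichter. Generalized secret sharing and monotone functions.
In \emph{CRYPTO}, 1988.

\bibitem{BKL}
A.~Blasiak, R.~Kleinberg and E.~Lubetzky. Lexicographic products and the power
of non-linear network coding. In \emph{FOCS}, 2011.

\bibitem{Csirmaz}
L.~Csirmaz. The size of a share must be large. \emph{J. Cryptology} 10(4), 1997.

\bibitem{FKMP}
O.~Farr\`as, T.~Kaced, S.~Mart\'in and C.~Padr\'o. Improving the linear
programming technique in the search for lower bounds in secret sharing.
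\emph{IEEE Trans. Inf. Theory} 66(11), 2020.

\bibitem{GR}
E.~G\"urp{\i}nar and A.~Romashchenko. How to use undiscovered information
inequalities: direct applications of the copy lemma. arXiv:1901.07476, 2019.

\bibitem{HLW}
D.~Haussler, N.~Littlestone and M.~K.~Warmuth. Predicting $\{0,1\}$-functions
on randomly drawn points. \emph{Information and Computation} 115(2), 1994.

\bibitem{MPY}
S.~Mart\'in, C.~Padr\'o and A.~Yang. Secret sharing, rank inequalities, and
information inequalities. \emph{IEEE Trans. Inf. Theory} 62(1), 2016.

\bibitem{MC}
F.~Mat\'u\v{s} and L.~Csirmaz. Entropy region and convolution.
\emph{IEEE Trans. Inf. Theory} 62(11), 2016.

\bibitem{PR}
T.~Pitassi and R.~Robere. Lifting Nullstellensatz to monotone span programs
over any field. In \emph{STOC}, 2018.

\bibitem{RT}
P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality
constraints using SDP hierarchies. In \emph{SODA}, 2012.

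\bibitem{RPRC}
R.~Robere, T.~Pitassi, B.~Rossman and S.~A.~Cook. Exponential lower bounds for
monotone span programs. In \emph{FOCS}, 2016.

\bibitem{Vinod}
V.~Vinod, A.~Narayanan, K.~Srinathan, C.~Pandu Rangan and K.~Kim. On the power
of computational secret sharing. In \emph{INDOCRYPT}, 2003.

\bibitem{Williamson}
C.~Williamson. Secret sharing at the Shannon ceiling. arXiv:2608.17047, 2026.

\bibitem{ZY97}
Z.~Zhang and R.~W.~Yeung. A non-Shannon-type conditional inequality of
information quantities. \emph{IEEE Trans. Inf. Theory} 43(6), 1997.

\bibitem{ZY98}
Z.~Zhang and R.~W.~Yeung. On characterization of entropy function via
information inequalities. \emph{IEEE Trans. Inf. Theory} 44(4), 1998.

\end{thebibliography}

\end{document}
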